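# Limiting spectral distribution of arbitrary polynomials in high dimensional autocovariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bhattacharjee and Bose (2016) proved that every symmetric polynomial in the sample autocovariance matrices $\hat\Gamma_u$ of a high dimensional moving average process has a limiting spectral distribution (LSD). They conjectured that the non-Hermitian matrices $\hat\Gamma_u$ also have one. We remove the symmetry assumption altogether: the spectral distribution of every polynomial in $\{\hat\Gamma_u,\hat\Gamma_u^*\}$ converges in probability to the Brown measure of the same polynomial in the free limit. The noise may be real or complex and may be discrete. If it is i.i.d., a finite variance is the only moment needed. For a process of finite order, the coefficient matrices need only be bounded and jointly convergent, and the convergence is almost sure when the noise has a bounded density.

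## 1. Introduction

Let $X_1,\dots,X_n$ be a sample from the $p$-dimensional MA($q$) process
$$X_t=\sum_{j=0}^q\psi_j\varepsilon_{t-j},\qquad \psi_0=I_p,\quad q\le\infty. \tag{1.1}$$
Here the $\psi_j$ are non-random $p\times p$ matrices, the noise $\varepsilon_t=(\varepsilon_{t,i})_{i\le p}$ has independent components, and $p/n\to y\in(0,\infty)$. The *sample autocovariance matrices* are
$$\hat\Gamma_u=\frac1n\sum_{t=1}^{n-u}X_tX_{t+u}^*,\qquad \hat\Gamma_{-u}=\hat\Gamma_u^*,\qquad u\ge0. \tag{1.2}$$
The empirical spectral distribution (ESD) of a matrix is the uniform distribution on its eigenvalues. Its weak limit, when there is one, is the LSD.

The Hermitian theory is well developed. Jin et al. (2014) found the LSD of $\hat\Gamma_u+\hat\Gamma_u^*$ for white noise, and Liu, Aue and Paul (2015) found it for simultaneously diagonalizable $\psi_j$. Bhattacharjee and Bose (2016) treated all symmetric polynomials, for jointly convergent $\psi_j$ and noise with all moments finite. Their method of moments cannot reach $\hat\Gamma_u$ itself, because moments do not control the eigenvalues of a non-normal matrix.

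The non-Hermitian results concern one matrix at a time. Bose and Hachem (2020) obtained the LSD of a circular version of $\hat\Gamma_1$ for white noise, and Yao and Yuan (2022) obtained that of $\hat\Gamma_u$ itself. Both papers require a fourth moment and complex noise not supported on a line. Bose and Hachem (2021) treated the circular version for complex Gaussian stationary processes, under lower bounds on the spectral density.

Non-Hermitian polynomials have been studied in other models. Cook, Guionnet and Husson (2022) treated quadratic polynomials in Ginibre matrices, and Han (2026a) treated every degree. Collins et al. (2026) settled all polynomials in GUE matrices. Han (2026b) proved convergence in probability for polynomials in Wigner matrices, or in i.i.d. matrices and their adjoints, assuming bounded densities and $2+\epsilon$ moments. These theorems do not allow deterministic matrices such as the $\psi_j$ or the time shift, and they do not allow discrete entries.

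Theorem 3.1 gives the LSD of every polynomial in the matrices (1.2). It needs no density and, for i.i.d. noise, no moment beyond the second. When $q<\infty$ it needs no lower bound on the spectral density.

The proof works with a matrix $L$ that is linear in the $\hat\Gamma_u$. We first show that $L$ has at most $n^{1-c}$ singular values below $n^{-1/4}$. The same estimate shows that the blocks of $L^{-1}$ are far from diagonal, and this property takes the place of a density. We then reveal the last observations in short blocks. Each block typically repairs two small singular values, until only boundedly many remain. One final block repairs the rest.

Several ideas come from earlier work. The reduction to irreducible pencils is as in Han (2026a), and Han (2026b) also pairs a pencil with its transpose. Tracking a truncated product of singular values by a random walk is due to Sah, Sahasrabudhe and Sawhney (2023), and has its roots in Costello, Tao and Vu (2006). Lemma 4.3 is a finite dimensional relative of the arguments of Mai, Speicher and Weber (2017) and Banna and Mai (2020).

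Section 2 recalls the Brown measure. Section 3 states the result and its limitations, and Section 4 contains the proofs.

## 2. Some notions from free probability

For freeness and semi-circle variables, see Nica and Speicher (2006). Let $\mathcal A$ be a von Neumann algebra with a faithful normal tracial state $\tau$. For $a\in\mathcal A$, put $|a|=(a^*a)^{1/2}$, and let $\tau\log|a|\in[-\infty,\infty)$ be the integral of the logarithm against the spectral distribution of $|a|$. Its exponential is the *Fuglede–Kadison determinant*.

For matrices over $\mathcal A$ we use the trace $\operatorname{Tr}\otimes\tau$. The determinant is multiplicative, and for a block triangular matrix it is the product of the determinants of the diagonal blocks.

The *Brown measure* of $a$ is the probability measure
$$\mu_a=\frac1{2\pi}\Delta_z\,\tau\log|a-z|,$$
with the Laplacian taken in the sense of distributions. It is the ESD if $a$ is a matrix, and the spectral distribution if $a$ is normal. See Brown (1986) and Haagerup and Schultz (2007).

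## 3. Main result

We make the following assumptions. The noise may depend on $n$.

**(A1)** The $\varepsilon_{t,i}$ are independent, $E\varepsilon_{t,i}=0$, $E|\varepsilon_{t,i}|^2=1$, and the family of all $|\varepsilon_{t,i}|^2$ is uniformly integrable.

**(A2)** Either all $\varepsilon_{t,i}$ and $\psi_j$ are real, and we put $\mathbb F=\mathbb R$; or $\sup|E\varepsilon_{t,i}^2|<1$, and we put $\mathbb F=\mathbb C$.

**(A3)** $\sup_p\|\psi_j\|<\infty$ for each $j$, and $p^{-1}\operatorname{Tr}$ of every polynomial in $\{\psi_j,\psi_j^*\}$ converges.

Only for $q=\infty$ do we also need the following.

**(A4)** $\sum_j\sup_p\|\psi_j\|<\infty$, and the least singular value of $\sum_je^{ij\theta}\psi_j$ is bounded below uniformly in $p$ and $\theta$.

The limit is built from the variables of Bhattacharjee and Bose (2016). Let $s$, $\{a_j\}$ and $\{c_u\}$ be free in a tracial space $(\mathcal A,\varphi)$. Here $s$ is a standard semi-circle variable, $c_u^*=c_{-u}$, and for non-constant monomials $m$,
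$$\varphi(m(a_j,a_j^*))=\frac y{1+y}\lim\frac1p\operatorname{Tr}m(\psi_j,\psi_j^*),\qquad \varphi(c_{u_1}\cdots c_{u_l})=\frac{I(\sum_i u_i=0)}{1+y}.$$
Then $a_0$ is a projection, and $\tau=y^{-1}(1+y)\varphi$ is a tracial state on $a_0\mathcal Aa_0$. With subscripts chosen to match (1.2), put
$$\gamma_u=(1+y)\sum_{j,j'=0}^q a_j\,s\,c_{u+j-j'}\,s\,a_{j'}^*\in a_0\mathcal Aa_0 .$$
We shall use their Theorem 3.1 for $q<\infty$ and uniformly bounded noise. It says that every symmetric polynomial in the $\hat\Gamma_u$ has an almost sure LSD, and that its expected moments converge to those of the same polynomial in the $\gamma_u$.

**Theorem 3.1.** *Suppose that (A1)–(A3) hold, that $p/n\to y\in(0,\infty)$, and that either $q<\infty$ or (A4) holds. Let $\Pi$ be any polynomial with complex coefficients in non-commuting variables indexed by $u\in\mathbb Z$.*

*(a) For every $z\ne\Pi(0)$,*
$$\frac1p\log|\det(\Pi(\hat\Gamma)-z)|\to\tau\log|\Pi(\gamma)-z|>-\infty\quad\text{in probability}.$$

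*(b) The ESD of $\Pi(\hat\Gamma)$ converges weakly in probability to the Brown measure of $\Pi(\gamma)$.*

*(c) If $q<\infty$ and the $\varepsilon_{t,i}$ have uniformly bounded densities on $\mathbb F$, both convergences hold almost surely.*

**Remark 3.1.** Assumption (A1) holds for any fixed i.i.d. noise with mean zero and variance one. For symmetric $\Pi$ and $q<\infty$, part (b) holds almost surely without a density. Indeed, changing one $\varepsilon_t$ changes $\Pi(\hat\Gamma)$ by a matrix of bounded rank, so McDiarmid's inequality applies to its spectral distribution function.

**Remark 3.2.** We do not prove almost sure convergence for non-symmetric $\Pi$ outside case (c). For $q=\infty$ we do not treat degenerate spectral densities, some of which are allowed in the Gaussian result of Bose and Hachem (2021). Also, (A2) excludes real noise with complex $\psi_j$, and (A1) excludes very sparse noise.

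### 3.1. Examples

**Example 1.** Let $X_t=\varepsilon_t$. The LSD of $\hat\Gamma_1$ depends only on $y$, so it is the rotation invariant law of Bose and Hachem (2020) and Yao and Yuan (2022). That law therefore also holds for real Gaussian noise, for random signs, and for noise with infinite fourth moment.

**Example 2.** Let $X_t=\varepsilon_t+2S\varepsilon_{t-1}$, where $S$ is the nilpotent shift. The spectral density is exponentially close to singular at every frequency. The population autocovariance $2S^*$ has ESD $\delta_0$, whereas its limit in moments has Brown measure uniform on a circle. Nevertheless, Theorem 3.1 applies to every polynomial in the sample autocovariances.

**Example 3.** Let $X_t=AX_{t-1}+\varepsilon_t$, where $\sup_p\|A\|<1$ and the $*$-moments of $A$ converge. Then $\psi_j=A^j$ satisfy (A3) and (A4).

## 4. Proofs

The letters $c,C$ denote positive constants independent of $n$. They may depend on fixed quantities such as a block length. "With high probability" means with probability tending to one.

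We write $\operatorname{tr}=p^{-1}\operatorname{Tr}$, $\|M\|_1=\operatorname{tr}|M|$ and $\|M\|_2^2=\operatorname{tr}M^*M$. Singular values $s_i(M)$ are in decreasing order. Let $D_j(M)$ be the product of all singular values of a square matrix $M$ except the $j$ smallest. If $\operatorname{rank}(M-M')\le h$, then $s_i(M')\ge s_{i+h}(M)$, and so
$$D_{j+h}(M')\ge\|M\|^{-h}D_j(M). \tag{4.1}$$

Let $w:\mathbb F\to\mathbb C$ be real linear of norm one, and let $b\in\mathbb C$. By (A2), $E|w(\varepsilon_{t,i})-b|^2\ge c+|b|^2$. Uniform integrability then gives, uniformly in $w,b,t,i$,
$$P(|w(\varepsilon_{t,i})-b|\ge c)\ge c. \tag{4.2}$$

### 4.1. Reduction to irreducible pencils

For $u\in\mathbb Z$, let $P_u$ be the square matrix with $(a,b)$ entry $I(b-a=u)$. Put $\hat\Gamma_u^{(t)}=n^{-1}XP_uX^*$, where $X=(X_1,\dots,X_t)$. A *pencil* is given by fixed $r\times r$ matrices $K$ and $K_u$, $|u|\le U$. We write
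$$L_t=K\otimes I_p-\sum_{|u|\le U}K_u\otimes\hat\Gamma^{(t)}_u,\qquad N=rp,$$
and define $L(\gamma)$ in the same way.

The pencil is *irreducible* if $K$ is invertible and the non-empty products of the $K^{-1}K_u$ span all $r\times r$ matrices. In that case
$$\sum_u\operatorname{range}K_u=\sum_u\operatorname{range}K_u^T=\mathbb C^r. \tag{4.3}$$

**Proposition 4.1.** *For an irreducible pencil, $p^{-1}\log|\det L_n|\to(\operatorname{Tr}\otimes\tau)\log|L(\gamma)|>-\infty$ in probability. In case (c) of Theorem 3.1 the convergence is almost sure.*

**Lemma 4.2.** *For any pencil, any Lipschitz function $f$, and $n_0\le n$ with $n_0/n\to1$, we have $\operatorname{tr}f(|L_{n_0}|)\to(\operatorname{Tr}\otimes\tau)f(|L(\gamma)|)$ in probability.*

*Proof.* Drop the $\psi_j$ with $j>A$. Truncate the noise at level $A$, then centre and rescale it. Let $X'$ be the resulting $p\times n$ data matrix and $L'$ its pencil. By the theorem of Bhattacharjee and Bose, traces of polynomials in its autocovariances converge in probability. Hence the moments of $|L'|^2$ converge, and the lemma holds for $L'$.

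Let $X$ be $(X_1,\dots,X_{n_0})$ padded with zero columns. Then $\limsup_n n^{-1}E\|X-X'\|_2^2\to0$ as $A\to\infty$. By Mirsky's inequality,
$$|\operatorname{tr}f(|L_{n_0}|)-\operatorname{tr}f(|L'|)|\le C\|L_{n_0}-L'\|_1\le Cn^{-1}\|X-X'\|_2(\|X\|_2+\|X'\|_2).$$
The limits for the truncated model tend to the $\gamma_u$ in norm, so the lemma follows. ∎

*Proof of Theorem 3.1(a), (b), given Proposition 4.1.* We may assume $\Pi(0)=0$. Split monomials repeatedly by the identity
$$\begin{pmatrix}1&-a\\0&1\end{pmatrix}\begin{pmatrix}f&a\\b&1\end{pmatrix}\begin{pmatrix}1&0\\-b&1\end{pmatrix}=\begin{pmatrix}f-ab&0\\0&1\end{pmatrix}.$$
This gives a pencil $L^z$ with $K=\operatorname{diag}(z,1,\dots,1)$ and with $K_u$ independent of $z$. It has the same determinant as $z-\Pi$, both at $\hat\Gamma$ and at $\gamma$.

For $z\ne0$, multiply by $K^{-1}$. Put the $K^{-1}K_u$ in a common block triangular form whose diagonal blocks have no proper invariant subspace. Both determinants factor over these blocks. By Burnside's theorem, each block of the pencil is irreducible or is the identity. This proves (a).

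Let $\mu_n$ be the ESD, and let $U_n(z)$ be the left side in (a). For $|z|=1$ we have $s_i(L_n^z)\le s_i(L_n^1)+2$. Jensen's formula gives
$$\int\log^+|\lambda|\,d\mu_n=\frac1{2\pi}\int_0^{2\pi}U_n(e^{i\theta})\,d\theta\le\operatorname{tr}\log(2+|L_n^1|). \tag{4.4}$$
By Lemma 4.2 and Minkowski's inequality, $U_n$ is therefore bounded in probability in $L^2$ of every compact set. For smooth compactly supported $f$, we may now pass to the limit in $\int f\,d\mu_n=(2\pi)^{-1}\int U_n\Delta f$ by dominated convergence (Tao and Vu 2010, Lemma 3.1). This proves (b). ∎

From now on the pencil is irreducible, and we first normalize it to $K=I$. Suppose that $\mathbb F=\mathbb R$ and that $K_{-u}^T=QK_uQ^{-1}$ for some $Q$ and all $u$. Schur's lemma gives $Q^T=\pm Q$. After multiplying the pencil by $Q$, we have
$$K^T=\pm K,\qquad K_u^T=\pm K_{-u},\qquad L_t^T=\pm L_t.$$
We then say that the pencil has *type* $\pm$. In all other cases it has *type* 0.

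A square matrix $M$ is *admissible* if $M^T=\pm M$ in type $\pm$. In type 0 every matrix is admissible. For admissible $M$ there are unitary $W,V$, equal to each other in type $\pm$, such that
$$W^TMV=\Sigma. \tag{4.5}$$
Here $\Sigma$ is the diagonal matrix of singular values, except that in type $-$ it consists of the blocks $s_{2i}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. These are the singular value, Takagi and Youla decompositions. In type $-$, the integers $r$ and $N$ are even.

### 4.2. Counting small singular values

Fix a non-random $n_0$ with $0\le n-n_0\le n/\log n$, and let $X=(X_1,\dots,X_{n_0})$.

If $q<\infty$, put $Y=n^{-1/2}(\varepsilon_{1-q},\dots,\varepsilon_{n_0})$. Then $n^{-1/2}X=\sum_j\psi_jYS_j$, where the $S_j$ select columns. If $q=\infty$, put $Y=n^{-1/2}X$.

In both cases $Y=n^{-1/2}\sum_x\varepsilon_xF_x$, where $x=(t,i)$ and the $F_x$ are non-random. With $b_x=\operatorname{Tr}|F_x|$,
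$$b_x\le C,\qquad\sum_xb_x\le Cn^2,\qquad\sum_x|\operatorname{Tr}F_x^*M|^2\ge c\operatorname{Tr}M^*M\quad\text{for all }M. \tag{4.6}$$
For $q=\infty$ this follows from (A4) and Parseval's identity.

Define the smoothed count $\mathcal N_\eta(M)=\operatorname{tr}\eta^2(M^*M+\eta^2)^{-1}$. It increases with $\eta$.

**Lemma 4.3.** *Let*
$$\mathcal L=B_0+\sum_{l\le m}B_l(Y-Y_0)C_l+\sum_{l\le m'}B_l'(Y^*-Y_0')C_l'$$
*be square of order $O(n)$. Suppose that $m,m'$ are fixed, and that all matrices other than $Y$ are non-random with bounded norms. Put $\alpha=8^{-m-m'}$. Then for $n^{-1/4}\le\eta\le1$,*
$$E\mathcal N_\eta(\mathcal L)\le\mathcal N_{\eta^\alpha}(B_0)+C\eta^\alpha,\qquad\operatorname{Var}\mathcal N_\eta(\mathcal L)\le C/(n\eta^2).$$

*Proof.* Let $H=\left(\begin{smallmatrix}0&\mathcal L\\\mathcal L^*&0\end{smallmatrix}\right)$ and $G=\eta^2(H^2+\eta^2)^{-1}=\operatorname{diag}(G_1,G_2)$. Write $H-EH=\sum_xH_x(\varepsilon_x)$, with each $H_x$ real linear. Define positive semi-definite matrices $a,b$ by
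$$a_{ll'}=\operatorname{tr}C_lG_2C_{l'}^*,\qquad b_{ll'}=\operatorname{tr}B_l^*G_1B_{l'},$$
and define $a',b'$ likewise from the primed matrices.

By the resolvent identity, $G$ is an $\eta^{-1}$-Lipschitz function of $H$, in both the operator norm and the trace norm. By the Efron–Stein inequality and (4.6), the variances of $\mathcal N_\eta(\mathcal L)$ and of all entries of $a,b,a',b'$ are at most $C/(n\eta^2)$.

*Step 1.* Let $f(\lambda)=\arctan(\lambda/\eta)$. Substituting $\lambda=\eta\tan\theta$ shows that
$$\frac{f(\lambda')-f(\lambda)}{\lambda'-\lambda}\ge\frac1\eta\cdot\frac{\eta^2}{\lambda'^2+\eta^2}\cdot\frac{\eta^2}{\lambda^2+\eta^2}.$$
Replace $\varepsilon_x$ by an independent copy $\varepsilon_x'$, obtaining $H'=H+\Delta_x$ and $G'$. Using exchangeability, and then expanding in eigenvectors of $H$ and $H'$, we get
$$2E\operatorname{Tr}H_x(\varepsilon_x)f(H)=E\operatorname{Tr}\Delta_x(f(H')-f(H))\ge\eta^{-1}E\operatorname{Tr}G'\Delta_xG\Delta_x .$$
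Summed over $x$, the left side is at most $CE\operatorname{Tr}|H-EH|\le Cn$.

The trace on the right is non-negative, so we may restrict it to the event $|\varepsilon_x|,|\varepsilon_x'|\le C$. For large $C$, the truncated covariance of $\varepsilon_x'-\varepsilon_x$ on $\mathbb F$ is bounded below, by (A1) and (A2). Replace $G$ and $G'$ by their value at $\varepsilon_x=0$, integrate over $\varepsilon_x,\varepsilon_x'$, and then restore $G$. The expected error is at most $C\eta^{-1}b_x^3n^{-3/2}$, and these errors sum to at most $Cn^{1/2}/\eta\le Cn\eta$.

Put $\mathcal S(M)=\sum B_lMC_l+\sum B_l'M^*C_l'$. We have shown that
$$\sum_x\sum_{\zeta\in\{1,i\}\cap\mathbb F}E\|G_1^{1/2}\mathcal S(\zeta F_x)G_2^{1/2}\|_2^2\le Cn\eta .$$
The summand is a non-negative real quadratic form in $\zeta F_x$. By the last bound in (4.6), the inequality remains true with the $F_x$ replaced by the matrix units.

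For the matrix units and $\zeta=1$, the sum equals $p(\operatorname{Tr}ab+\operatorname{Tr}a'b')+O(1)$. Indeed, each term mixing $M$ and $M^*$ is $p^{-1}$ times the sum of the entrywise products of two bounded matrices. With the variance bounds, we obtain
$$\operatorname{Tr}(Ea\,Eb)+\operatorname{Tr}(Ea'\,Eb')\le C\eta. \tag{4.7}$$

*Step 2.* We use induction on $m+m'$, the case $m+m'=0$ being trivial. For $0\le G_0\le I$, $\delta>0$ and square $M$,
$$\operatorname{tr}G_0\le\mathcal N_\delta(M)+\delta^{-1}\|MG_0\|_1. \tag{4.8}$$
This follows by writing $I=\delta^2(M^*M+\delta^2)^{-1}+(M^*M+\delta^2)^{-1}M^*M$. Note also that $\|\mathcal LG_2\|,\|G_1\mathcal L\|\le\eta$, and that $\operatorname{tr}G_1=\operatorname{tr}G_2=\mathcal N_\eta(\mathcal L)$.

Suppose that $Ea$ has an eigenvalue at most $\eta^{1/2}$. After a unitary change of the $B_l$ and $C_l$ that leaves $\mathcal L$ fixed, we have $Ea_{11}\le\eta^{1/2}$. Put $\mathcal L'=\mathcal L-B_1(Y-Y_0)C_1$. By Cauchy–Schwarz, $E\|\mathcal L'G_2\|_1\le C\eta^{1/4}$. So (4.8) gives
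$$E\mathcal N_\eta(\mathcal L)\le E\mathcal N_{\eta^{1/8}}(\mathcal L')+C\eta^{1/8},$$
and the induction hypothesis applies to $\mathcal L'$. The same argument works if $Ea'$ has such an eigenvalue.

Otherwise, (4.7) gives $\operatorname{Tr}Eb+\operatorname{Tr}Eb'\le C\eta^{1/2}$, and hence $E\|G_1B_0\|_1\le C\eta^{1/4}$. Now apply (4.8) with $M=B_0^*$ and $\delta=\eta^{1/8}$. ∎

**Corollary 4.4.** *Let $\mathcal M=A_0+\sum_lA_l\hat\Gamma^{(n_0)}_{u_l}A_l'$ be square of order $O(n)$, with a fixed number of terms and non-random bounded coefficients. Let $\mathcal M_0$ be obtained by replacing $Y,Y^*$ by any non-random bounded matrices $Y_0,Y_0'$. Then for some $\alpha>0$ and all $n^{-1/4}\le\eta\le1$,*
$$E\mathcal N_\eta(\mathcal M)\le\mathcal N_{C\eta^\alpha}(\mathcal M_0)+C\eta^\alpha .$$
*For fixed $\eta$, the same bound holds for $\mathcal N_\eta(\mathcal M)$ with high probability.*

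*Proof.* Apply Lemma 4.3 to
$$\mathcal L=\begin{pmatrix}A_0&n^{-1/2}(A_lXP_{u_l})_l\\-n^{-1/2}(X^*A_l')_l&I\end{pmatrix}.$$
This matrix maps $(v,n^{-1/2}(X^*A_l'v)_l)$ to $(\mathcal Mv,0)$. So the min–max principle gives $\mathcal N_\eta(\mathcal M)\le\mathcal N_\eta(\mathcal L)$. Its value $B_0$ at $(Y_0,Y_0')$ is $\operatorname{diag}(\mathcal M_0,I)$ multiplied on both sides by bounded matrices with bounded inverses. So $\mathcal N_\delta(B_0)\le\mathcal N_{C\delta}(\mathcal M_0)+C\delta^2$. ∎

Taking $Y_0=Y_0'=0$ gives, for some $\alpha\in(0,1]$,
$$E\,\#\{i:s_i(L_{n_0})\le\eta\}\le Cp\,\eta^\alpha,\qquad n^{-1/4}\le\eta\le1. \tag{4.9}$$

### 4.3. Non-degeneracy of the quadratic forms

A *block* of length $k$ at time $t\ge n_0$ consists of $X_{t+1},\dots,X_{t+k}$. We condition on the noise up to time $t$, which we call the *past*. The $kp$ variables $\varepsilon_{t+a,i}$ are the *block variables*, and each has one or two real coordinates. Since $\psi_0=I$, we have the following fact.

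**(T)** On a time interval of bounded length, the observations are a block triangular function of the noise in that interval, plus terms involving earlier noise. The diagonal blocks are the identity, so this linear map has a bounded inverse.

For an admissible $N\times N$ matrix $R$, put
$$\Xi=n^{-1/2}I_r\otimes(X_{t+1},\dots,X_{t+k}),\qquad\mathcal H=\Xi^*R\,\Xi .$$
Then $\mathcal H$ is admissible of order $rk$, and it is quadratic in the block variables.

Let $p'=\lfloor p/2\rfloor$. Call the block variables with $i\le p'$ *upper*, and those with $i>p-p'$ *lower*. For a linear functional $\lambda$ on the admissible matrices of order $rk$, consider the matrix of second derivatives $\partial_x\partial_{x'}\lambda(\mathcal H)$. Here $x$ runs over the real coordinates of upper variables and $x'$ over those of lower variables. This matrix depends only on $R$, $\lambda$ and the $\psi_j$.

We call $R$ *$c$-regular* if, for every $\lambda$ of norm one, this matrix has at least $cp$ singular values of size at least $c/n$.

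**Lemma 4.5.** *For each $k$ there are $c>0$ and an event $\Omega_k$ of high probability, determined by the noise up to time $n_0$, on which every admissible $R$ with $\operatorname{rank}(L_{n_0}R-I)\le cp$ is $c$-regular.*

*Proof. Step 1: it suffices to treat one $\lambda$.* Fix $\beta>0$. By (4.9), with high probability $L_{n_0}$ has at most $\beta p$ singular values below some constant $\delta_\beta$. (Corollary 4.4 gives this bound with high probability, not only in expectation.) If $\operatorname{rank}(L_{n_0}R-I)\le\beta p$, then $R$ is the sum of a matrix of norm at most $1/\delta_\beta$ and one of rank at most $2\beta p$.

The matrix of second derivatives is bilinear in $(\lambda,R)$. Its norm is at most $C\|\lambda\|\|R\|/n$, and its rank is at most $C\operatorname{rank}R$. So the conclusion for one $\lambda$ extends, with a smaller $c$, to a neighbourhood of $\lambda$. The unit sphere is compact, so we may fix $\lambda$.

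*Step 2: one block of the derivative matrix.* For an $r\times r$ matrix $T$, put $R[T]=\sum T_{ll'}R_{ll'}$, where the $R_{ll'}$ are the $p\times p$ blocks of $R$. Then
$$\lambda(\mathcal H)=n^{-1}\sum_{a,b}X_{t+a}^*R[T_{ab}]X_{t+b}$$
for a non-zero admissible array $(T_{ab})$. Choose $(a,b)$ with $T_{ab}\ne0$ and $a+b$ maximal.

By (T), the second derivatives in $\varepsilon_{t+a}$ and $\varepsilon_{t+b}$ form the matrix $n^{-1}(R[T_{ab}]+R[T_{ba}]^T)$ when $\mathbb F=\mathbb R$. In type $\pm$ this equals $2n^{-1}R[T_{ab}]$. When $\mathbb F=\mathbb C$, the derivatives in $\bar\varepsilon_{t+a}$ and $\varepsilon_{t+b}$ form $n^{-1}R[T_{ab}]$.

It therefore suffices to find $cp$ singular values of size at least $c$ in the upper right $p'\times p'$ corner $\rho$ of
$$R[T]+R^T[T'].$$
Here $T\ne0$, and $T'=0$ unless $\mathbb F=\mathbb R$ and the type is 0.

*Step 3: a point where $\rho$ has large rank.* Let $\tilde L$ be the pencil with coefficients $K^T$ and $K_{-u}^T$, so that $\tilde L=L^T$ for real data. Expand $L^{-1}[T]+\tilde L^{-1}[T']$ as a formal power series in non-commuting variables $\Gamma_u$.

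Some non-empty word $\Gamma_{u_1}\cdots\Gamma_{u_l}$ has a coefficient $\omega\ne0$. If $T'=0$, this follows from irreducibility. Otherwise $(K_u)$ and $(K_{-u}^T)$ are non-isomorphic irreducible families. By the density theorem, their paired products span all pairs of $r\times r$ matrices, and the claim follows again.

Let $m=\lfloor c_1p\rfloor$ with $c_1$ small. Choose distinct coordinate vectors $e_{i,a}$, for $i\le l+1$ and $a\le m$, with $e_{1,a}$ among the first $p'$ and $e_{l+1,a}$ among the last $p'$. Put
$$A_u=\sum_{i:u_i=u}\sum_ae_{i,a}e_{i+1,a}^T .$$
Products of more than $l$ of these matrices vanish, so $L(A)$ and $\tilde L(A)$ have bounded inverses. The corresponding corner $\rho(A)$ contains the submatrix $\omega I_m$.

Choose times $t_{i,a}\in(U,n_0-U]$, for $i\le l$ and $a\le m$, more than $2U$ apart. Let $Z$ have column $e_{i,a}$ at time $t_{i,a}$. Let $Z'$ have row $e_{i+1,a}^T$ at time $t_{i,a}+u_i$. All other columns and rows are zero. Then $A_u=ZP_uZ'$ for $|u|\le U$.

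If $q=\infty$, take $Y_0=Z$ and $Y_0'=Z'$. If $q<\infty$, cut time into intervals of a fixed length $b$, and invert the triangular map in (T) on each interval. This gives a bounded $Y_0$ such that $\sum\psi_jY_0S_j$ equals $Z$ outside the first $q$ columns of each interval. Construct $Y_0'$ from $Z'$ in the same way. The resulting matrices differ from the $A_u$ by rank $O(n/b)$.

*Step 4: transfer to the data.* Let $\mathbb L$ be the direct sum of $r$ copies of $L_{n_0}$ and, if $T'\ne0$, of $r$ copies of $L_{n_0}^T$. Let $\mathbb S$ be the corresponding sum of copies of $R$ and $R^T$. Then $\rho=B'\mathbb SB$ for non-random bounded matrices $B,B'$. Put
$$\mathcal M=\begin{pmatrix}\mathbb L&B\\B'&0\end{pmatrix}.$$
By Step 3 and a Schur complement, $\mathcal M(A)$ has at most $p'-m$ singular values below some constant. For large $b$, the matrix $\mathcal M_0$ has at most $p'-0.9m$ such values.

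Apply Corollary 4.4 with a small fixed $\eta$. With high probability, $\mathcal M$ has at most $p'-m/2$ singular values below a constant $c_2$.

The vectors $v$ with $\mathbb L\mathbb SBv=Bv$ form a subspace of codimension at most $2rcp$. For these vectors, $\mathcal M(-\mathbb SBv,v)=(0,-\rho v)$. So for small $c$, the min–max principle shows that $\rho$ has at least $m/4$ singular values of size at least $c_2$. ∎

### 4.4. Anti-concentration

Let $F$ be a complex polynomial of degree at most $D$ in the real coordinates of the block variables. For a set $J$ of block variables, put
$$[F]_{D,J}=\max|\partial_{x_1}\cdots\partial_{x_D}F|,$$
where $x_1,\dots,x_D$ are real coordinates of $D$ *different* variables outside $J$. For a complex vector $\xi$, write $\partial_\xi=\sum\xi_x\partial_x$.

We use the following theorem of Razborov and Viola (2013); see also Meka, Nguyen and Vu (2016, Theorem 1.3). Suppose that a real multilinear polynomial of degree $D$ in independent random signs has $m$ monomials of degree $D$, in disjoint sets of variables, with coefficients of modulus at least one. Then it falls in any given open unit interval with probability at most $Cm^{-1/(D2^{D+1})}$.

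**Lemma 4.6.** *Given $D$ and $\epsilon>0$, there are $m$ and $c$ with the following property. Let $\mathcal P$ be a family of polynomials of degree at most $D$. Suppose that for every $J$ with $|J|\le m$, some $F\in\mathcal P$ has $[F]_{D,J}\ge\delta$. Then with probability at least $1-\epsilon$, some $F\in\mathcal P$ has $|F(\varepsilon)|\ge c\delta$.*

*Proof.* The case $D=0$ is trivial. Otherwise, choose greedily $\lfloor m/D\rfloor$ disjoint sets of $D$ variables, each carrying a derivative of size at least $\delta$ of some $F_i\in\mathcal P$. For a suitable choice of signs, $F=\sum\pm F_i$ has such a derivative on at least half of the sets. It suffices to bound $|F(\varepsilon)|$ from below.

Realize each variable as $(\varepsilon'+\varepsilon'')/2+\sigma(\varepsilon'-\varepsilon'')/2$, with independent copies $\varepsilon',\varepsilon''$ and a random sign $\sigma$. Given the copies, $F$ is a multilinear polynomial in the signs.

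The coefficient belonging to one of our sets is a real multilinear function of its $D$ differences $\varepsilon'-\varepsilon''$. By (4.2), applied $D$ times, it has modulus at least $c\delta$ with probability at least $c$. These events are independent over the sets. So, for large $m$, with probability at least $1-\epsilon/2$ there are at least $cm$ such coefficients. Now apply the theorem to $\operatorname{Re}F$ or $\operatorname{Im}F$. ∎

In the next two lemmas, $R$ is $c$-regular and $\ell$ is a real affine map from the block variables to $\mathbb C^s$. We consider polynomials $\mathcal F(H,\ell)$ with $H$ admissible of order $rk$. In their *weighted degree*, $H$ has weight two and $\ell$ has weight one. We write $\partial_E$ for the derivative in $H$ in an admissible direction $E$. The integers $k,s,D$ are fixed, and $n$ is large.

**Lemma 4.7.** *If $\mathcal F$ has weighted degree at most $D$, $\|E\|\le1$ and $|J|$ is bounded, then*
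$$[\mathcal F(\mathcal H,\ell)]_{D,J}\ge n^{-3}\,[(\partial_E\mathcal F)(\mathcal H,\ell)]_{D-2,J}.$$

*Proof.* Let $x_1,\dots,x_{D-2}$ attain the maximum on the right. Define the linear functional
$$\lambda(E')=\partial_{x_1}\cdots\partial_{x_{D-2}}\{(\partial_{E'}\mathcal F)(\mathcal H,\ell)\}.$$
We choose complex unit vectors $\xi$ and $\xi'$, supported on upper and lower variables respectively. We require them to vanish on $J$ and on the variables containing the $x_i$, and to satisfy
$$\partial_\xi\ell=\partial_{\xi'}\ell=0,\qquad\partial_{x_i}\partial_\xi\mathcal H=\partial_{x_i}\partial_{\xi'}\mathcal H=0\quad\text{for all }i.$$
These are boundedly many linear conditions. By regularity, we can also arrange $|\lambda(\partial_\xi\partial_{\xi'}\mathcal H)|\ge c\|\lambda\|/n$. The chain rule gives
$$\partial_\xi\partial_{\xi'}\{\mathcal F(\mathcal H,\ell)\}=(\partial_{E'}\mathcal F)(\mathcal H,\ell)+(\partial_H^2\mathcal F)(\mathcal H,\ell)[\partial_\xi\mathcal H,\partial_{\xi'}\mathcal H],\qquad E'=\partial_\xi\partial_{\xi'}\mathcal H .$$
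Apply $\partial_{x_1}\cdots\partial_{x_{D-2}}$. The first term becomes $\lambda(E')$. The second vanishes, because $(\partial_H^2\mathcal F)(\mathcal H,\ell)$ has degree at most $D-4$ and its two arguments do not depend on the $x_i$. Expanding $\xi$ and $\xi'$ in coordinates costs a factor of at most $Cn$. ∎

For a polynomial, $\|\cdot\|$ denotes the largest modulus of a coefficient. The next lemma requires no non-degeneracy of $\ell$.

**Lemma 4.8.** *Let $M\ge n$. Suppose that $\mathcal F$ has weighted degree at most $D$, and that all coefficients of $\mathcal F$, $\mathcal H$ and $\ell$ are at most $M$ in modulus. For each $\epsilon>0$ there is $C$ such that*
$$P\big(\|\mathcal F(\cdot,\ell)\|\ge M^{-1},\ |\mathcal F(\mathcal H,\ell)|\le M^{-C}\big)\le\epsilon .$$

*Proof.* Let $m$ be given by Lemma 4.6 for $\epsilon/2$ and all degrees up to $D$, and put $m_1=m+D$. Large constants $A'$ and $A$ will be chosen at the end, in that order. Until then, constants $C$ do not depend on them.

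*Step 1: splitting $\ell$.* Let $\Lambda_J$ be the matrix of the linear part of $\ell$ in the variables outside $J$. Let $\nu$ be the largest $i\le s$ such that
$$\min\{s_i(\Lambda_J):|J|\le(s-i+1)m_1\}\ge M^{-A^i},$$
with $\nu=0$ if there is none. Put $\sigma=M^{-A^\nu}\le1/M$.

By maximality, there is $J$ with $|J|\le(s-\nu)m_1$ and $s_{\nu+1}(\Lambda_J)\le\sigma^A$. If $\nu=s$, take $J$ empty. After a unitary change of coordinates, $\ell=(\ell_1,\ell_2)\in\mathbb C^\nu\times\mathbb C^{s-\nu}$ has two properties:

- The linear part of $\ell_2$ outside $J$ has norm at most $\sigma^A$.
- The linear part of $\ell_1$ outside $J$ has $\nu$th singular value at least $\sigma/2$, even after any $m_1$ further variables are removed.

Condition on the variables in $J$. We may work on the event that all block variables are at most $n^3$ in modulus. There $\mathcal H$ and $\ell$ are at most $M^C$.

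Let $\mathcal F_0(H,\ell_1)$ be $\mathcal F$ with $\ell_2$ frozen at its value when the variables outside $J$ vanish. Replacing $\mathcal F$ by $\mathcal F_0$ changes both quantities in the lemma by at most $\sigma^{A-C}$. So for large $A$ we may assume $\|\mathcal F_0\|\ge\sigma^C$.

*Step 2: choosing a leading part.* Group the monomials of $\mathcal F_0$ by the pair (weighted degree, degree in $H$). List the groups as $\mathcal F^{(1)},\mathcal F^{(2)},\dots$ in increasing lexicographic order. Choose $i$ to maximize $\|\mathcal F^{(i)}\|\sigma^{-A'i}$, and put $\beta=\|\mathcal F^{(i)}\|$. Then $\beta\ge\sigma^{CA'}$, and all later groups have norm at most $\sigma^{A'}\beta$.

Let $(d,e)$ be the pair belonging to $\mathcal F^{(i)}$, and put $\mathcal F_1=\sum_{i'\le i}\mathcal F^{(i')}$. Differentiate $\mathcal F_1$ a total of $e$ times in $H$, along a largest monomial of $\mathcal F^{(i)}$. The result has weighted degree $d-2e$. Its top part is a form $\mathcal Q(\ell_1)$ in $\ell_1$ alone, with $\|\mathcal Q\|\ge c\beta$.

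Let $J'\supset J$ have at most $m$ further elements. In the symmetric multilinear form of $\mathcal Q$, replace the arguments one at a time by derivatives $\partial_x\ell_1$, each time using a new variable outside $J'$. By Step 1, each replacement costs a factor of at most $C\sqrt n/\sigma$. Hence $[\mathcal Q(\ell_1)]_{d-2e,J'}\ge\sigma^C\beta$.

Lemma 4.7, applied $e$ times, now gives $[\mathcal F_1(\mathcal H,\ell_1)]_{d,J'}\ge\sigma^C\beta$. By Lemma 4.6, $|\mathcal F_1(\mathcal H,\ell_1)|\ge\sigma^C\beta$ with probability at least $1-\epsilon/2$.

Choose $A'$ so large that the later groups are negligible against this bound. Then choose $A$ so large that $\sigma^{A-C}$ is negligible too. Since $\sigma\ge M^{-A^s}$, the lemma follows. ∎

### 4.5. Repairing two singular values

Put $g=2rU+2$ and $k=2gr(2U+1)$. Let $\mathcal K=\sum_uK_u\otimes P_u$, an admissible matrix of order $rk$. For a block at time $t$, put
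$$L'=L_t-\Xi\mathcal K\Xi^* .$$
The difference $L_{t+k}-L'$ consists of terms that pair a new observation with one of the last $U$ old ones. Hence
$$\operatorname{rank}(L_{t+k}-L')\le2rU=g-2. \tag{4.10}$$

**Lemma 4.9.** *For each $\epsilon>0$ there are $j_0$ and $C$ such that the following holds for large $n$. Let $n_0\le t\le n-k$, and let $j$ be even and determined by the past, with $j_0\le j\le n/\log n$. On $\Omega_k$, with conditional probability at least $1-\epsilon$,*
$$D_{j-g}(L')\ge n^{-C}D_j(L_t).$$

*Proof.* We may assume $D_j(L_t)>0$. Apply (4.5) to $L_t$. Let $W_1,V_1,\Sigma_1$ correspond to the $N-j$ largest singular values, and let $W_0,V_0$ consist of the remaining columns. The matrix $R=V_1\Sigma_1^{-1}W_1^T$ is admissible, and $\operatorname{rank}(L_{n_0}R-I)=o(n)$. So $R$ is regular on $\Omega_k$.

*Step 1: a family of polynomials.* Let $W_2,V_2$ each consist of $g$ orthonormal vectors, in the ranges of $W_0$ and $V_0$ respectively. We require $W_2^TL_tV_2=0$, and $W_2=V_2$ in type $\pm$. Put $\ell=W_2^T\Xi$ and $\ell'=\Xi^*V_2$.

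Write $\mathcal K=BB'^T$, where $B$ and $B'$ have $d=\operatorname{rank}\mathcal K$ columns. Two Schur complements give
$$\det\big((W_1,W_2)^TL'(V_1,V_2)\big)=\det\Sigma_1\cdot\mathcal F(\mathcal H,\ell,\ell'),\qquad\mathcal F=\det\begin{pmatrix}0&\ell B\\B'^T\ell'&I-B'^THB\end{pmatrix}.$$
Hence $D_{j-g}(L')\ge D_j(L_t)\,|\mathcal F(\mathcal H,\ell,\ell')|$.

The polynomial $\mathcal F$ has weighted degree at most $2d$. Let $m$ be given by Lemma 4.6 for this degree, and put $j_0=2rkm+2g$. It suffices to show that for each $J$ with $|J|\le m$, some choice of $W_2,V_2$ gives
$$[\mathcal F(\mathcal H,\ell,\ell')]_{2d,J}\ge n^{-C}. \tag{4.11}$$

We choose $W_2,V_2$ so that $\ell$ and $\ell'$ do not depend on the variables in $J$. This imposes at most $2rkm$ linear conditions on each column. At least $2g$ dimensions remain, which is enough to meet $W_2^TL_tV_2=0$. In type $\pm$ we use the fact that a symmetric or skew form on $\mathbb C^{2g}$ has an isotropic subspace of dimension $g$.

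*Step 2: derivatives in $H$.* Let $Z$ and $Z'$ each have $g$ independent columns, in the ranges of $\mathcal K$ and $\mathcal K^T$ respectively. In type $\pm$ we take $Z'=Z$.

There is an admissible $E$ such that the form $y'^TEy$, restricted to these ranges, has right kernel spanned by $Z$ and left kernel spanned by $Z'$. In type $-$ this uses that $d$ and $g$ are even. In adapted bases, one reads off that
$$\partial_E^{\,d-g}\mathcal F=\text{const}\cdot\det(\ell Z)\det(Z'^T\ell'), \tag{4.12}$$
with a non-zero constant independent of $n$.

Divide the block into $2g$ consecutive groups, each consisting of $r$ windows of $2U+1$ times. Let $a(i,l)$ be the centre of window $l$ in group $i$. Put
$$Z_i=\sum_{l\le r}\mathcal K(e_l\otimes e_{a(i,l)}),\qquad\zeta_i=\Xi Z_i=n^{-1/2}\sum_{l,u}K_ue_l\otimes X_{t+a(i,l)-u}.$$
In type 0 and for $i>g$, use $\mathcal K^T$ and $\bar\Xi$ here in place of $\mathcal K$ and $\Xi$. The $Z_i$ are non-zero and have disjoint supports.

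In type 0, take $Z=(Z_1,\dots,Z_g)$ and $Z'=(Z_{g+1},\dots,Z_{2g})$. The product in (4.12) is then
$$\mathcal Q=\det\big(W_2^T(\zeta_1,\dots,\zeta_g)\big)\det\big(V_2^T(\zeta_{g+1},\dots,\zeta_{2g})\big).$$
In type $\pm$, take the columns $Z_i+\theta_iZ_{g+i}$, $i\le g$. Let $\mathcal Q$ be the coefficient of $\theta_1\cdots\theta_g$ in the product. At $\zeta_{g+i}=\zeta_i$ it equals $2^g\det(V_2^T(\zeta_1,\dots,\zeta_g))^2$.

In both cases $\mathcal Q$ is a fixed linear combination of derivatives of $\mathcal F$ of order $d-g$ in $H$. It is multilinear in $\zeta_1,\dots,\zeta_{2g}$. Moreover, $|\mathcal Q|\ge1$ when these vectors are the conjugates of the columns of $W_2$ and $V_2$.

*Step 3: derivatives in the noise.* By (4.3) and (T), there is a complex vector $\xi_i$ of norm at most $C\sqrt n$, supported on the noise in group $i$, for which $\partial_{\xi_i}\zeta_i$ is any prescribed unit vector. Also $\partial_{\xi_i}\zeta_{i'}=0$ for $i'<i$. Hence
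$$\partial_{\xi_1}\cdots\partial_{\xi_{2g}}\mathcal Q=\mathcal Q(\partial_{\xi_1}\zeta_1,\dots,\partial_{\xi_{2g}}\zeta_{2g}),$$
and this can be made at least one in modulus. Since $\mathcal Q$ does not involve the variables in $J$, we get $[\mathcal Q]_{2g,J}\ge n^{-C}$. Lemma 4.7, applied $d-g$ times, gives (4.11). ∎

### 4.6. Repairing the last singular values

The terms discarded in (4.10) must now be kept.

**Lemma 4.10.** *For each even $j$ and $\epsilon>0$ there are $k'$ and $C$ such that the following holds for large $n$. Let $t=n-k'\ge n_0$ and $M\ge n^8$. Suppose that $\Omega_{k'}$ holds, that $s_{N-j}(L_t)\ge1/M$, and that $\|E(X_s\mid\text{past})\|\le n^3$ for $1\le s\le n$. Then with conditional probability at least $1-\epsilon$,*
$$|\det L_n|\ge M^{-C}D_j(L_t).$$

*Proof.* In the decomposition (4.5) of $L_t$, replace the $j$ smallest singular values by one. Call the result $L^\circ$, and put $R=(L^\circ)^{-1}$. Then $|\det L^\circ|=D_j(L_t)$, both $L^\circ$ and $R$ have norm at most $M$, and $R$ is regular. In this proof, $\Xi$ and $\mathcal K$ refer to the block of length $k'$.

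Choose a $p\times e$ matrix $B$ over $\mathbb F$, with $e=U+4rj$ orthonormal columns. Its complex span is to contain $X_{t-U+1},\dots,X_t$, together with the $r$ components of every vector in the ranges of $L^\circ-L_t$ and its adjoint. Put $\hat\Xi=(I_r\otimes B,\ \Xi)$. Then
$$L_n=L^\circ-\hat\Xi\hat{\mathcal K}\hat\Xi^*,\qquad\hat{\mathcal K}=\begin{pmatrix}\mathcal K_{11}&\mathcal K_{12}\\\mathcal K_{21}&\mathcal K\end{pmatrix}.$$
The matrix $\hat{\mathcal K}$ is admissible, is determined by the past, and has norm at most $M^C$.

Call a time $a$ *inner* if $U<a\le k'-U$. The rows of $\mathcal K_{21}$ and the columns of $\mathcal K_{12}$ at inner times vanish. We have
$$\frac{\det L_n}{\det L^\circ}=\mathcal F(\mathcal H,\ell,\ell'),\qquad\mathcal F=\det(I-\hat{\mathcal K}\hat H),\qquad\hat H=\begin{pmatrix}H_{11}&\ell'\\\ell&H\end{pmatrix},$$
where $H_{11}$, $\ell$ and $\ell'$ are the corresponding blocks of $\hat\Xi^*R\hat\Xi$. The block $H_{11}$ is determined by the past, and $\ell,\ell'$ are real affine in the block variables.

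By Lemma 4.8, with a power of $M$ in place of $M$, it suffices to show that
$$\|\mathcal F(\cdot,\ell,\ell')\|\ge M^{-C} \tag{4.13}$$
with probability at least $1-\epsilon/2$. Let $\Phi$ consist of the rows of $\mathcal K\ell$ at inner times, and let $\Phi'$ consist of the columns of $\ell'\mathcal K$ at inner times.

*Step 1: an algebraic fact.* Consider arbitrary admissible data of the above shape. We claim that if $\mathcal F(H,\ell,\ell')=0$ for all admissible $H$, then $\Phi$ or $\Phi'$ has rank less than $re$.

Take $H$ for which $I-\hat{\mathcal K}\hat H$ has maximal rank. Consider vectors $y=(y_1,y_2)$ and $y'=(y_1',y_2')$ with
$$y=\hat{\mathcal K}\hat Hy,\qquad y'^T=y'^T\hat H\hat{\mathcal K}.$$
Both equations have non-zero solutions. The row vector $y'^T\hat H$ lies in the left kernel of $I-\hat{\mathcal K}\hat H$. Since no perturbation of $H$ increases the rank, $y_2'^TEy_2=0$ for every admissible $E$.

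- In type 0, this gives $y_2=0$ or $y_2'=0$.
- In type $+$, the two equations coincide. Taking $y'=y$ gives $y_2=0$.
- In type $-$, the equations again coincide, and the map $y\mapsto y_2$ has rank at most one on the solution space. That space has even dimension, because it is isomorphic to the kernel of the skew matrix $\left(\begin{smallmatrix}\hat{\mathcal K}&-I\\I&-\hat H\end{smallmatrix}\right)$ of even order. So some non-zero solution has $y_2=0$.

If $y_2=0$ and $y\ne0$, then $y_1\ne0$, and the inner rows of $y=\hat{\mathcal K}\hat Hy$ read $\Phi y_1=0$. The case $y_2'=0$ gives $y_1'^T\Phi'=0$. This proves the claim.

Regard the coefficients of $\mathcal F(\cdot,\ell,\ell')$ as polynomials in the remaining admissible data. By the claim and the Nullstellensatz, a fixed power of the product of any two $re\times re$ minors, one of $\Phi$ and one of $\Phi'$, lies in the ideal generated by these coefficients. The data are at most $M^C$ with high probability. So (4.13) follows once each of $\Phi,\Phi'$ has such a minor of modulus at least $M^{-2re}$.

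*Step 2: finding the minors.* The rows of $\Phi$ at an inner time $a$ form the matrix
$$\Phi_a=n^{-1/2}\sum_u(K_u\otimes X_{t+a+u}^*)\,R\,(I_r\otimes B).$$
Go through disjoint windows $[a-U,a+U]$ in order, selecting rows. As long as fewer than $re$ rows have been selected, take a unit vector $v$ in their common kernel. This vector is determined by the noise before the current window.

We have $\|R(I_r\otimes B)v\|\ge1/M$. By (4.3) and (T), some entry of $\Phi_av$ is a real affine function of the noise in the window, with a coefficient of modulus at least $c/(nM)$. By (4.2), this entry exceeds $M^{-2}$ in modulus with conditional probability at least $c_0$, where $c_0$ depends only on the noise. When it does, select that row. Its distance from the span of the earlier rows is at least $M^{-2}$.

If $k'$ is large in terms of $re$ and $\epsilon$, we select $re$ rows with probability at least $1-\epsilon/8$. They give the required minor. The same argument applies to $\Phi'$. ∎

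### 4.7. Proof of Proposition 4.1

Let $k$ be as in Section 4.5, and put $h=2r(k+U)$. Then $\operatorname{rank}(L_{t+k}-L_t)\le h$. Let $j_0$ be given by Lemma 4.9 with failure probability $e^{-h}/4$.

Fix $\epsilon>0$, and choose an even $j_1$ with $(1+2e^{j_0+h})e^{-j_1}\le\epsilon$. Let $k'$ be given by Lemma 4.10 for $j_1$ and $\epsilon$. With $\alpha$ as in (4.9), put
$$j_*=2\lceil n^{1-\alpha/8}\rceil,\qquad n_0=n-k'-2kj_*,\qquad\Theta=\prod_{i\le N}\max\big(s_i(L_{n_0}),n^{-1/4}\big).$$

For $n^{-1/4}\le\delta\le1$,
$$0\le\operatorname{tr}\log\max(|L_{n_0}|,\delta)-\frac1p\log\Theta=\frac1p\int_{n^{-1/4}}^\delta\#\{i:s_i(L_{n_0})\le\eta\}\,\frac{d\eta}\eta .$$
By (4.9), the right side has expectation at most $C\delta^\alpha$. Apply Lemma 4.2 and let $\delta\to0$. This gives
$$p^{-1}\log\Theta\to(\operatorname{Tr}\otimes\tau)\log|L(\gamma)|>-\infty\quad\text{in probability}. \tag{4.14}$$

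The following events all have high probability:

- The events $\Omega_k$ and $\Omega_{k'}$ hold.
- The matrix $L_{n_0}$ has at most $j_*$ singular values below $n^{-1/4}$.
- Every $X_s$ with $1\le s\le n$, and its conditional mean given the noise up to time $n-k'$, has norm at most $n^3$.

On these events, all the matrices $L_t$ and $L'$ have norm at most $n^7$, and $D_{j_*}(L_{n_0})\ge n^{-Cj_*}\Theta$. Also $\operatorname{rank}(L_t-L_{n_0})=O(j_*)$ for $n_0\le t\le n$. So (4.1) gives
$$D_j(L_t)\le n^{Cj_*}\Theta\qquad(n_0\le t\le n,\ 0\le j\le j_1+1). \tag{4.15}$$

Now reveal $2j_*$ blocks of length $k$, at the times $t_i=n_0+ik$. Put $j(0)=j_*$. If $j(i)\ge j_0$ and the inequality of Lemma 4.9 holds for $j=j(i)$, put $j(i+1)=j(i)-2$. Otherwise put $j(i+1)=j(i)+h$.

In both cases, (4.1) and (4.10) give, on the events above,
$$D_{j(i+1)}(L_{t_{i+1}})\ge n^{-C}D_{j(i)}(L_{t_i}).$$
On $\Omega_k$, since $e^{-2}+1/4<1/2$,
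$$E\big(e^{j(i+1)}\mid\text{noise up to }t_i\big)\le\tfrac12e^{j(i)}+e^{j_0+h}.$$
Iterating gives $E(e^{j(2j_*)};\Omega_k)\le1+2e^{j_0+h}$. So $j(2j_*)\le j_1$ with probability at least $1-\epsilon-o(1)$. In that case, at time $t=n-k'$,
$$D_{j_1}(L_t)\ge n^{-Cj_*}\Theta .$$

Together with (4.15), this gives
$$s_{N-j_1}(L_t)=\frac{D_{j_1}(L_t)}{D_{j_1+1}(L_t)}\ge\frac1M,\qquad M=n^{Cj_*}=e^{o(n)}.$$
Lemma 4.10 and (4.15) now show that
$$M^{-C}\Theta\le|\det L_n|\le M\Theta$$
with probability at least $1-2\epsilon-o(1)$. Since $\epsilon$ is arbitrary, (4.14) proves convergence in probability.

### 4.8. Almost sure convergence

Let $q<\infty$, and suppose that the densities are uniformly bounded. We make every exceptional probability summable.

The norm bounds fail with probability $O(n^{-4})$. Changing one $\varepsilon_t$ changes every pencil, and the matrix $\mathcal M$ of Lemma 4.5, by a matrix of bounded rank. So if $f$ is monotone with oscillation $O(\log n)$, McDiarmid's inequality shows that $\operatorname{tr}f(|\cdot|)$ is within $n^{-1/3}$ of its mean, outside an event of probability $e^{-n^c}$. This handles the singular value counts that define $\Omega_k$ and $\Omega_{k'}$, and the count below $n^{-1/4}$. After cutting off the logarithm at $n^7$, it also handles (4.14) and the right side of (4.4).

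Next, let $F$ be any non-zero polynomial of bounded degree in the block variables. We claim that
$$P\big(|F|\le n^{-C}\|F\|\big)\le n^{-3}. \tag{4.16}$$
We may assume that all block variables are at most $n^4$ in modulus. Let $F_d$ be the homogeneous part of degree $d$, and choose $d$ to maximize $\|F_d\|n^{Ad}$. Then $\|F_d\|\ge n^{-Ad}\|F\|$, and the higher parts contribute at most $n^{C-A}\|F_d\|$.

Condition on all variables except those in a largest monomial of $F_d$. Then $\sum_{d'\le d}F_{d'}$ is a polynomial in boundedly many real coordinates, and it still has that coefficient. By the multivariate Remez inequality (Brudnyi and Ganzburg 1973), the part of our box where its modulus is at most $n^{-C}\|F_d\|$ has volume at most $n^{-4}$, for some $C$ independent of $A$. The densities are bounded, so taking $A$ large proves (4.16).

By (4.11) and (4.16), the failure probability in Lemma 4.9 becomes $n^{-3}$. So, outside an event of summable probability, no step with $j(i)\ge j_0$ fails, and the walk ends at or below $j_0+h$. Take an even $j_1\ge j_0+h$.

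In Lemma 4.10 with $\epsilon=1/2$, the polynomial $\det L_n/\det L^\circ$ is at least $M^{-C}$ in modulus at some point with coordinates at most $n^3$. Hence it has a coefficient of modulus at least $M^{-C}$, for a larger $C$. By (4.16), the failure probability there also becomes $n^{-3}$.

The Borel–Cantelli lemma completes the proof of Proposition 4.1. The argument of Section 4.1, with Fubini's theorem, then gives Theorem 3.1(c). ∎
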